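\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Hilbertian Algebras and the Closed Ideal Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a commutative Banach algebra of dimension greater than one
has a nontrivial closed ideal provided that its underlying Banach space
is isomorphic to a Hilbert space. This settles the Hilbert space case of
the \emph{closed ideal problem}. In operator terms, a commutative algebra
on Hilbert space has a nontrivial invariant subspace if it has a
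rationally strictly cyclic vector for which countably many denominators
suffice. No compactness is assumed. The restriction on the denominators
cannot be removed: we construct an operator whose weakly closed algebra is
both confluent and transitive. Thus a commutative transitive algebra can
have the closability property.
\end{abstract}
\maketitle

\section{Introduction}

The invariant subspace problem for Hilbert space was answered in the
negative in December 2026 \cite{Claude}, shortly after the construction in
\cite{OpenAI} of an operator whose commutant is a proper transitive
algebra. (An algebra of operators is transitive if it has no nontrivial
closed invariant subspace.) In view of these examples, one would like to
know which hypotheses still force a commutative algebra of operators on a
Hilbert space to have an invariant subspace.

A natural hypothesis is that the space be the algebra itself. A commutative
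Banach algebra acts on itself by multiplication, and the invariant
subspaces of this action are the closed ideals. The closed ideal problem
asks whether a commutative Banach algebra of dimension greater than one
must have a nontrivial closed ideal; see \cite{Esterle,Dales}. Gelfand
theory settles the unital case, and with it the case of commutative
algebras with a strictly cyclic vector \cite{Lambert}. The difficulty lies
with radical integral domains. For these, Lomonosov's theorem \cite{Lom}
produces a closed ideal when some nonzero multiplication operator is
compact. Cusack \cite{Cusack} showed that several questions about automatic
continuity reduce to the existence of closed ideals.

A weaker way of identifying a Hilbert space with an algebra was studied by
Bercovici, Douglas, Foias, and Pearcy \cite{BDFP}, in connection with
Arveson's work \cite{arv} on the transitive algebra problem. They consider
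algebras $\mathcal A$ for which every vector $h$ is a fraction, in the
sense that $Bh=Xh_0$ for a fixed vector $h_0$ and some $B,X\in\mathcal A$
with $B$ injective. A commutative algebra of this kind has the closability
property, so that every $2$-transitive algebra containing it is weakly
dense. The main examples in \cite{BDFP} are confluent algebras arising from
the $H^\infty$ functional calculus, and they have many invariant subspaces.
This leads to the question of whether such a representation by fractions
is compatible with transitivity.

In this paper we solve the closed ideal problem, in the affirmative, for
algebras which are isomorphic to Hilbert spaces (Theorem
\ref{thm:main}). We also answer the question about fractions. A commutative
algebra cannot be transitive if countably many denominators $B$ suffice
(Theorem \ref{thm:denom}), but it can be transitive if no restriction is
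placed on them (Theorem \ref{thm:example}).

The proof of the closed ideal theorem is by contradiction. Section
\ref{sec:prelim} contains preliminaries. In Section \ref{sec:gauges} we
introduce gauges, which are seminorms playing the role of approximate
ideals. The main estimate is proved in Section \ref{sec:thinning}: a random
vector which satisfies many weak independent constraints can be replaced by
a nonrandom one, at the price of discarding a small proportion of the
constraints. In Section \ref{sec:system} we combine weak constraints into
stronger ones, and repeat this through all countable ordinals. Separability
then allows us, in Section \ref{sec:ideals}, to descend through this
hierarchy infinitely many times, and the limit generates a proper closed
ideal. That section also contains applications, including one to automatic
continuity. Section \ref{sec:example}, which does not depend on Sections
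\ref{sec:gauges}--\ref{sec:ideals}, contains the transitive confluent
algebra.

Several ingredients have earlier sources. The minimizers used in Section
\ref{sec:gauges} are relatives of the extremal vectors of Ansari and Enflo
\cite{AE}. Section \ref{sec:thinning} uses the orthogonal decomposition of
Hoeffding \cite{Hoeffding}. The interplay of separability and countable
ordinals goes back to Szlenk \cite{Szlenk}, and the last iteration in
Section \ref{sec:ideals} is of the Mittag-Leffler type used by Esterle
\cite{Esterle}. The construction in Section \ref{sec:example} is a version
of the coupled block method of \cite{Claude}, as presented in
\cite{CCFH,MG}. The coupling of nilpotent blocks, their separation by
polynomials, and the averaging argument for transitivity belong to that
method. The new point in that section is confluence.

\section{Preliminaries\label{sec:prelim}}

All spaces are complex, and algebras need not have a unit. A
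\emph{Hilbertian algebra} is a Banach algebra whose norm is equivalent to a
Hilbert space norm. Multiplying the latter by a constant, we always assume
that the norm is a Hilbert space norm and that $\|ab\|\le\|a\|\|b\|$.

We write $\mathcal L(\mathcal H)$ for the algebra of bounded operators on a
Hilbert space $\mathcal H$, $\mathcal A'$ for the commutant of
$\mathcal A\subset\mathcal L(\mathcal H)$, and $\mathcal W_T$ for the weakly
closed unital algebra generated by $T$. The following terms come from
\cite{BDFP}. A vector $h_0$ is \emph{rationally strictly cyclic} for a
unital algebra $\mathcal A$ if for each $h\in\mathcal H$ there are
$B,X\in\mathcal A$ with $B$ injective and $Bh=Xh_0$. The algebra is
\emph{confluent} if any two nonzero vectors $h_1,h_2$ satisfy
$B_1h_1=B_2h_2$ for some injective $B_1,B_2\in\mathcal A$. It has the
\emph{closability property} if all densely defined linear transformations
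commuting with it are closable. A commutative algebra with a rationally
strictly cyclic vector has the closability property
\cite[Theorem 4.4]{BDFP}. If, in addition, its nonzero elements are
injective, then it is confluent \cite[Proposition 4.8]{BDFP}.

\begin{lem}\label{lem:reduction}
Let $A$ be a commutative Hilbertian algebra with $\dim A>1$ and without
nontrivial closed ideals.
\begin{enumerate}
\item The ideal $aA$ is dense for every $a\ne0$, the algebra has no zero
divisors, and all of its elements are quasinilpotent.
\item Some separable closed subalgebra of $A$ satisfies the same
hypotheses.
\end{enumerate}
\end{lem}

\begin{proof}
The product is not identically zero, since otherwise every subspace would
be an ideal. The closed ideal $\{a:aA=0\}$ is therefore zero, and so
$\overline{aA}=A$ for $a\neq0$. If also $ab=0$, then $bA=0$ and $b=0$. The
kernel of a character would be a nontrivial closed ideal, so there are no
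characters. This proves (1).

For (2), choose a countable $\mathbb Q(i)$-subalgebra $D$, containing two
linearly independent vectors, with the following property. Whenever
$u,c\in D$, the numbers $K,\eta$ are rational, and the inequalities
$\|b\|<K$, $\|ub-c\|<\eta$ have a solution $b\in A$, they have a solution in
$D$. Let $u\in\overline D\setminus\{0\}$, $c\in D$, and let $\eta>0$ be
rational. Pick $b\in A$ with $\|ub-c\|<\eta$ and a rational $K>\|b\|$. Pick
$u'\in D$ such that $\|u'b-c\|<\eta$ and $K\|u-u'\|<\eta$. A solution
$b'\in D$ of the inequalities for $u'$ satisfies $\|ub'-c\|<2\eta$. Thus
$u\overline D$ is dense in $\overline D$.
\end{proof}

From here through the proof of Theorem \ref{thm:main}, we assume that $A$ is
a separable algebra as in Lemma \ref{lem:reduction}, and we fix a unit
vector $x\in A$. We have $x\in\overline{x^nA}$ for every $n$. The following
observation will supply the contradictions.

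\begin{lem}\label{lem:null}
Let $p_n$ be seminorms on $A$ such that $p_n(a)\le\|a\|$ and
$p_n(ab)\le p_n(a)\|b\|$ for all $a,b$. If $p_n(a)\to0$ for some $a\ne0$,
then $p_n(x)\to0$.
\end{lem}

\begin{proof}
The set $\{a:p_n(a)\to0\}$ is a closed ideal.
\end{proof}

\section{Gauges\label{sec:gauges}}

\begin{defn}
A \emph{gauge} is a continuous seminorm $q$ on $A$ which satisfies the
parallelogram law and the inequality $q(ab)\le q(a)\|b\|$ for $a,b\in A$. It
is $(\ve,\delta)$-\emph{small} if there exists $w\in A$ with
$\|w-x\|\le\ve$ and $q(w)\le\delta$.
\end{defn}

Write $q(a)^2=\langle Sa,a\rangle$ with $S\ge0$, and set $Q_q=S(I+S)^{-1}$.
Then $0\le Q_q\le I$ and
\[
|a|_q^2:=\langle Q_qa,a\rangle=\min\{\|a-z\|^2+q(z)^2:z\in A\}.
\]
The minimizer is $z=(I-Q_q)a$, so it satisfies $\|z\|\le\|a\|$. One may think
of $|a|_q$ as the distance from $a$ to an approximate ideal. If $q$ is
$(\ve,\delta)$-small, then $|x|_q^2\le\ve^2+\delta^2$.

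\begin{lem}\label{lem:base}
For each $\ve>0$ there exists $c>0$ such that, for every $\delta>0$, some
$(\ve,\delta)$-small gauge $q$ satisfies $|x|_q=c$.
\end{lem}

\begin{proof}
Choose $b\ne0$ with $\|x^2b-x\|\le\ve/2$, and $c\in(0,1)$ with
$c\|b\|\le\ve/2$. Given $\delta$, set $r=\delta/\|b\|$ and
\[
p(a)^2=\inf\Big\{\sum_{i\ge0}r^{2i}\|g_i\|^2:
a=g_0+\sum_{i\ge1}x^ig_i\Big\}.
\]
Since $x$ is quasinilpotent, $\sum_i r^{-2i}\|x^i\|^2<\infty$. Hence $p$ is
the quotient norm associated with a bounded map from a Hilbert space onto
$A$, and it is equivalent to the norm of $A$. It is a gauge, and
$p(xa)\le rp(a)$. As $t$ runs over $(0,\infty)$, the number $|x|_{tp}$ varies
continuously from $0$ to $1$. Choose $q=tp$ with $|x|_q=c$, let $z$ be the
minimizer for $x$, and set $w=bxz$. Then $\|w-x\|\le c\|b\|+\ve/2\le\ve$ and
$q(w)\le\|b\|rq(z)\le\delta$.
\end{proof}

A \emph{random gauge} is a gauge-valued function on a finite probability
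space. It is $(\ve,\delta)$-small if all of its values are. Let
$(q_j)_{j\in J}$ be a finite family of independent random gauges. For
$F\subset J$ we set
\[
q_F=\Big(\sum_{j\in F}q_j^2\Big)^{1/2},\quad Q_F=\E Q_{q_F},\quad
P_F=I-Q_F,\quad |a|_F=\langle Q_Fa,a\rangle^{1/2},
\]
and we abbreviate $|a|_{\{j\}}$ to $|a|_j$. Thus
\begin{equation}\label{eq:energy}
|a|_F^2=\min\E\big(\|a-z\|^2+q_F(z)^2\big),
\end{equation}
where $z$ ranges over random vectors. The minimizer has mean $P_Fa$.

\begin{lem}\label{lem:rules}
The following hold for $F,G\subset J$ and $a,b\in A$.
\begin{enumerate}
\item $|ab|_F\le|a|_F\|b\|$, and $|a|_F\le|a|_G\le\|a\|$ if $F\subset G$.
\item $|ab|_{F\cup G}\le|a|_F\|b\|+\|a\|\,|b|_G$.
\item $\|a-P_Fa\|\le|a|_F$ and $\sum_{j\in F}|P_Fa|_j^2\le|a|_F^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be the minimizer for $|a|_F$, and $z'$ the one for $|b|_G$. Part (1)
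follows from (\ref{eq:energy}), using $zb$ as a competitor in the first
inequality. For (2) use $zz'$. We have
\[
\|ab-zz'\|\le\|b\|\|a-z\|+\|a\|\|b-z'\|,
\]
$q_F(zz')\le\|b\|q_F(z)$, and $q_G(zz')\le\|a\|q_G(z')$, so the triangle
inequality gives (2).

The first assertion in (3) holds because $Q_F^2\le Q_F$. For the second,
set $h=P_Fa=\E z$, and let $z_j$ be the conditional expectation of $z$ given
$q_j$. By independence, the vectors $z_j-h$ are orthogonal projections of
$z-h$ onto mutually orthogonal subspaces. Hence
$\sum_j\E\|z_j-h\|^2\le\E\|z-h\|^2\le\E\|z-a\|^2$. Also
$\E q_j(z_j)^2\le\E q_j(z)^2$ by convexity. Now use $z_j$ as a competitor for
$|h|_j$, and sum over $j$.
\end{proof}

If $R$ is a random subset of $J$, then $Q_R$ denotes the average of the
operators $Q_F$ over the values $F$ of $R$, and
$|a|_R^2=\langle Q_Ra,a\rangle$. For $\tau\in[0,1]$, let $J[\tau]$ be the
random subset which contains each element independently with probability
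$\tau$. By Lemma \ref{lem:rules}(1), $|a|_{J[\tau]}$ is nondecreasing in
$\tau$. We write $J[*]$ for the random subset obtained by first choosing
$\tau$ uniformly in $[0,1]$, and then choosing $J[\tau]$.

\section{Averaging and Thinning\label{sec:thinning}}

The mean of a random vector satisfying random constraints need not satisfy
those constraints. We show that it nearly does, after multiplication by
$x$, if each constraint is weak and some of them are discarded. The
estimate does not depend on the number of constraints.

\begin{lem}\label{lem:poly}
Given $\rho\in(0,1)$ and $\gamma>0$, there is a polynomial $\phi$ such that
$\phi(0)=1$ and $\rho^{s/2}|\phi(s)|\le\gamma$ for $s=1,2,\dots$.
\end{lem}

\begin{proof}
It suffices to show that the sequences $(\rho^{s/2}\phi(s))_{s\ge0}$ are
dense in $c_0$. If $\mu\in\ell^1$ annihilates them, then the function
$\sum_s\mu_s\rho^{s/2}\zeta^s$, analytic for $|\zeta|<\rho^{-1/2}$, vanishes
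at $\zeta=1$ along with all of its derivatives. Hence $\mu=0$.
\end{proof}

\begin{prop}\label{pro:flat}
Given $\rho\in(0,1)$ and $\gamma>0$, there exists $\ve>0$ with the following
property. For every $N$ there exists $\delta>0$ such that any family
$(q_j)_{j\in J}$ of $N$ independent $(\ve,\delta)$-small random gauges
satisfies
\[
|xP_Ja|_{J[\rho]}\le\gamma\|a\|,\qquad a\in A.
\]
\end{prop}

\begin{proof}
We may assume that $\gamma\le1$, and it suffices to prove the inequality
with $4\gamma$ in place of $\gamma$. Choose
$\phi(t)=\sum_{n=0}^mc_nt^n$ by Lemma \ref{lem:poly}, and $b\in A$ with
$\|x^{2m+1}b-x\|\le\gamma$. The constants $C,C_1,C_2$ below depend only on
$\rho,\phi$, and $b$. We take $\ve\le1$.

Realize the gauges on a product $\Omega=\prod_j\Omega_j$ of finite
probability spaces, with $q_j$ depending only on $\omega_j$. Choose
$w_j:\Omega_j\to A$ such that $\|w_j-x\|\le\ve$ and $q_j(w_j)\le\delta$
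everywhere, and let $\bar w_j$ be its mean.

Let $\mathcal K$ be a Hilbert space which is an $A$-module, with
$\|ak\|\le\|a\|\|k\|$. On $L^2(\Omega,\mathcal K)$, let $E_j$ denote averaging
over $\omega_j$, and set $D_j=I-E_j$. The operators
\[
D_S=\prod_{j\in S}D_j\prod_{j\notin S}E_j,\qquad S\subset J,
\]
are mutually orthogonal projections with sum $I$. Define
\[
L_jy=w_j\big(\bar w_jD_jy-E_j(w_jD_jy)\big).
\]
Clearly $L_j=L_jD_j$, and
$E_jL_jy=\bar w_jE_j(w_jD_jy)-\bar w_jE_j(w_jD_jy)=0$. Thus
$L_j=D_jL_jD_j$. The operator $L_j$ commutes with $E_i$ and $L_i$ for
$i\ne j$, and with multiplication by elements of $A$. Moreover,
\[
L_jy-x^2D_jy=(w_j\bar w_j-x^2)D_jy-w_jE_j\big((w_j-x)D_jy\big),
\]
so that $\|L_j-x^2D_j\|\le5\ve$. It follows that $L=\sum_jL_j$ commutes with
every $D_S$, and that $\|L-sx^2\|\le5\ve s$ on the range of $D_S$, where
$s=|S|$. Set
\[
\Phi(L)=b\sum_{n=0}^mc_nx^{2(m-n)}L^n,
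\]
where $x^0$ acts as the identity. On the range of $D_\varnothing$ we have
$\Phi(L)=x^{2m}b$. On the range of $D_S$ we have
\begin{equation}\label{eq:Phi}
\|\Phi(L)-\phi(s)x^{2m}b\|\le C\ve s^m,\qquad\|\Phi(L)\|\le C(1+s)^m.
\end{equation}
These estimates hold for every module $\mathcal K$ and every index set.

Now let $\|a\|=1$, let $z$ be the minimizer for $|a|_J$, and let
$h=\E z=P_Ja$. We have $\E\|z\|^2\le1$ and $\sum_j\E q_j(z)^2\le1$. For
$G\subset J$ set
\[
z_G=\sum_{S\subset G}D_Sz,\qquad y_G=x\Phi(L)z_G.
\]
Thus $z_G$ is the average of $z$ over the variables outside $G$. Let $G$ have
the distribution of $J[\rho]$, independently of $\omega$. By
(\ref{eq:energy}),
\begin{equation}\label{eq:two}
|xh|_{J[\rho]}^2\le\E\|xh-y_G\|^2+\sum_{j\in J}\E\big(1_{j\in G}\,q_j(y_G)^2\big).
\end{equation}

We begin with the first term. The vector $D_\varnothing y_G=x^{2m+1}bh$ is
within $\gamma$ of $xh$. For $S\neq\varnothing$, the component $D_Sy_G$ equals
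$x\Phi(L)D_Sz$ with probability $\rho^s$, and it is zero otherwise. Since
$\|x^{2m+1}b\|\le2$, (\ref{eq:Phi}) gives
\[
\E\|xh-y_G\|^2\le\gamma^2+\sup_{s\ge1}\rho^s\big(2|\phi(s)|+C\ve s^m\big)^2
\le\gamma^2+(2\gamma+C_1\ve)^2.
\]

To estimate the second term, fix $j$ and put $L'=L-L_j$. Then
$\Phi(L)=\Phi(L')+L_j\Psi$, where $\|\Psi\|$ and $\|\Phi(L')\|$ are bounded
in terms of $N,\phi,b$. The values of $L_j\Psi z_G$ are multiples of $w_j$,
and for every $g\in A$ we have
\[
q_j(w_jg)\le\delta\|g\|,\qquad q_j(xg)\le\ve q_j(g)+\delta\|g\|.
\]
Consequently, for a constant $C_3$ depending only on $N,\phi,b$,
\[
\E\big(1_{j\in G}\,q_j(y_G)^2\big)^{1/2}\le
\ve\,\E\big(1_{j\in G}\,q_j(\Phi(L')z_G)^2\big)^{1/2}+C_3\delta.
\]
Fix $\omega_j$, and let $\mathcal K$ be the Hilbert module obtained by
completing $A$ in the seminorm $q_j(\omega_j)$. Let $D'_S$ be the projections
associated with the remaining variables. When $j\in G$ we have
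$z_G=\sum_{S\subset G\setminus\{j\}}D'_Sz$. Orthogonality and (\ref{eq:Phi}),
applied in $\mathcal K$, yield
\[
\E\big(1_{j\in G}\,q_j(\Phi(L')z_G)^2\big)\le
\sum_{S\subset J\setminus\{j\}}\rho^sC^2(1+s)^{2m}\,\E q_j(D'_Sz)^2
\le C_2^2\,\E q_j(z)^2.
\]
The second term in (\ref{eq:two}) is therefore at most
$(C_2\ve+\sqrt NC_3\delta)^2$. Choose $\ve$ so that $C_1\ve\le\gamma$ and
$C_2\ve\le\gamma$, and then $\delta$ so that $\sqrt NC_3\delta\le\gamma$. The
right side of (\ref{eq:two}) is then at most $14\gamma^2$.
\end{proof}

\section{A Transfinite System of Gauges\label{sec:system}}

We need limits of random gauges, and we need to combine these limits with
one another. It is convenient to retain only the operators $Q_F$.

Let $\Sigma=\bigcup_{\alpha<\omega_1}\Sigma_\alpha$ be a well ordered set of
\emph{symbols}, in which each $\Sigma_\alpha$ has order type $\omega$ and
precedes $\Sigma_\beta$ for $\alpha<\beta$. The elements of $\Sigma_\alpha$ are
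said to have \emph{level} $\alpha$. Each symbol has countably many
predecessors. To each symbol $\sigma$ of positive level we assign a
\emph{size} $\ve(\sigma)\in\{1/k:k\ge1\}$, in such a way that every size
occurs infinitely often in every positive level. Symbols of level zero have
no size.

\begin{defn}
Consider a family of operators $0\le Q_F\le I$ on $A$, indexed by the finite
subsets $F$ of an initial segment of $\Sigma$. We call the family
\emph{realizable} if the following holds for every finite subset $F_0$ of
this segment, every finite set $V\subset A$, and every $\delta>0$. There are
independent random gauges $(q_\sigma)_{\sigma\in F_0}$ such that $q_\sigma$ is
$(\ve(\sigma),\delta)$-small whenever $\sigma\notin\Sigma_0$, and
\[
\|Q_Fa-\E Q_{q_F}a\|<\delta,\qquad F\subset F_0,\ a\in V.
\]
\end{defn}

We use the notations $P_F$, $|a|_F$, $Q_R$, and $|a|_R$ for such families as
well. Because the approximation is in the strong operator topology, the
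preceding estimates pass to the limit.

\begin{lem}\label{lem:inherit}
A realizable family satisfies the conclusions of Lemma \ref{lem:rules}, and
$|x|_\sigma\le\ve(\sigma)$ for $\sigma\notin\Sigma_0$. If $\rho,\gamma,\ve$
are as in Proposition \ref{pro:flat}, then
$|xP_Ja|_{J[\rho]}\le\gamma\|a\|$ for all $a\in A$ and every finite set $J$
of symbols of size at most $\ve$.
\end{lem}

\begin{proof}
Each inequality involves finitely many operators $Q_F$, and it is preserved
by strong limits of contractions. In the last assertion $J$ is fixed while
$\delta\to0$.
\end{proof}

Call a level $\Sigma_\beta$, $\beta\ge1$, \emph{substantial} for a realizable
family if it lies in the segment on which the family is defined and, for
every $k$,
\[
\inf\{|x|_\sigma:\sigma\in\Sigma_\beta,\ \ve(\sigma)=1/k\}>0.
\]
The next result combines symbols of arbitrarily small size into a
constraint of prescribed strength.

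\begin{lem}\label{lem:threshold}
For every $\ve>0$ there exist $c,K>0$ with the following property. If
$\Sigma_\beta$ is substantial for a realizable family and $\gamma>0$, then
there are a finite set $J\subset\Sigma_\beta$ of symbols of size at most
$\gamma$, and a vector $w=xg$ with $\|g\|\le K$, such that
\[
\|w-x\|\le\ve/2,\qquad|x|_{J[*]}>c,\qquad|w|_{J[*]}\le\gamma.
\]
\end{lem}

\begin{proof}
Choose $b\ne0$ with $\|x^4b-x\|\le\ve/4$, put $K=\|b\|$, and choose $c>0$ with
$3c<\|x^2\|$ and $16cK\le\ve$. Given $\gamma$, choose $\rho\in(0,1)$ with
$(1-\rho)K^2\le\gamma^2/2$. Choose $k$ so large that $1/k\le\min\{c,\gamma\}$,
and that the last assertion of Lemma \ref{lem:inherit} applies to symbols
of size $1/k$ with the parameters $\rho$ and $\gamma/(2K)$. List the symbols
of size $1/k$ in $\Sigma_\beta$ as $\sigma_1,\sigma_2,\dots$, and put
$J_N=\{\sigma_1,\dots,\sigma_N\}$.

We claim that $|x^2|_{J_N}\to\|x^2\|$. Let $h$ be a weak cluster point of the
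bounded sequence $P_{J_N}x^2$. Lemma \ref{lem:rules}(3) and weak lower
semicontinuity give $\sum_i|h|_{\sigma_i}^2\le1$, so that
$|h|_{\sigma_i}\to0$. Since $\inf_i|x|_{\sigma_i}>0$, Lemma \ref{lem:null}
shows that $h=0$. Thus $P_{J_N}x^2\to0$ weakly, which proves the claim.

For any finite $J$ and $G\subset J$ we have
$|x^2|_J\le|x|_G+|x|_{J\setminus G}$. If $G$ has the distribution of
$J[1/2]$, then so does $J\setminus G$. Therefore
\[
|x^2|_J\le2|x|_{J[1/2]}\le2\sqrt2\,|x|_{J[*]}\le3|x|_{J[*]}.
\]
By the claim, there is a first $N\ge1$ such that $|x|_{J_N[*]}>c$. Set $J=J_N$.
By minimality and Lemma \ref{lem:rules}(2),
\[
|x^3|_J\le|x^2|_{J_{N-1}}+|x|_{\sigma_N}\le4c.
\]
Put $h=P_Jx^3$, $g=bh$, and $w=xg$. Then $\|g\|\le K$ and $\|h-x^3\|\le4c$, so
that $\|w-x\|\le4cK+\ve/4\le\ve/2$. Finally,
$|w|_{J[\rho]}\le K|xh|_{J[\rho]}\le\gamma/2$, and hence
\[
|w|_{J[*]}^2\le|w|_{J[\rho]}^2+(1-\rho)K^2\le\gamma^2.\qedhere
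\]
\end{proof}

\begin{prop}\label{pro:system}
There is a realizable family defined on all of $\Sigma$ with the following
properties.
\begin{enumerate}
\item Every positive level is substantial.
\item For each symbol $\sigma$ of level $\alpha\ge2$ there are ordinals
$\beta_n\in[1,\alpha)$, and finite sets $J_n\subset\Sigma_{\beta_n}$ of symbols
of size at most $1/n$, such that
\[
Q_{F\cup\{\sigma\}}=\lim_{n\to\infty}Q_{F\cup J_n[*]}
\]
in the weak operator topology, for every finite set $F$ of predecessors of
$\sigma$. For each $\beta<\alpha$ we have $\beta_n\ge\beta$ when $n$ is large.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:base} there are $(1/(2k),1/n)$-small gauges $p_{k,n}$ for
which $|x|_{p_{k,n}}$ is positive and depends only on $k$. Label the symbols
of $\Sigma_0$ by the pairs $(k,n)$, and define $Q_F$ for $F\subset\Sigma_0$ by
means of these nonrandom gauges.

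Let $\sigma$ have level $\alpha\ge1$ and size $1/k$, and suppose that the
family has been constructed on the predecessors of $\sigma$. We choose random
finite sets $R_n$ of predecessors, and vectors $w_n$, such that
\begin{equation}\label{eq:Rn}
\|w_n-x\|\le\frac1{2k},\qquad|w_n|_{R_n}\to0,\qquad|x|_{R_n}\ge c_k,
\end{equation}
where $c_k>0$ depends only on $k$. If $\alpha=1$, take $R_n=\{(k,n)\}$. If
$\alpha\ge2$, choose ordinals $\beta_n$ as in (2), apply Lemma
\ref{lem:threshold} to $\Sigma_{\beta_n}$ with $\ve=1/k$ and $\gamma=1/n$, and
take $R_n=J_n[*]$. In either case, any given finite set of symbols is
disjoint from all values of $R_n$ when $n$ is large.

The space $A$ is separable, and there are only countably many finite sets
$F$ of predecessors of $\sigma$. Passing to a subsequence, we may thus assume
that $Q_{F\cup R_n}$ converges weakly for each of them. Define
$Q_{F\cup\{\sigma\}}$ to be the limit. Then $|x|_\sigma\ge c_k$, and (2) holds
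if $\alpha\geq2$.

It remains to check realizability for a set $F_0\cup\{\sigma\}$, where $F_0$
precedes $\sigma$. Let $V$ be a finite subset of the unit ball, and let
$0<\delta\le1/(2k)$. Discard finitely many $n$, so that the values of $R_n$
miss $F_0$ and $|w_n|_{R_n}^2<\delta^3$. By Mazur's theorem there are finitely
many positive weights $\lambda_n$, with sum $1$, such that
\[
\Big\|Q_{F\cup\{\sigma\}}a-\sum_n\lambda_nQ_{F\cup R_n}a\Big\|<\delta,
\qquad F\subset F_0,\ a\in V.
\]
Apply realizability to the finite set consisting of $F_0$ and the symbols
which occur in these $R_n$. Use a tolerance less than $\delta$, and so small
that the finitely many strict inequalities just listed remain true when each
$Q_G$ is replaced by $\E Q_{q_G}$.

Define a random gauge $q$ as follows: choose $n$ with probability
$\lambda_n$, choose a value $G$ of $R_n$, and take $q=q_G$. This gauge is
independent of those indexed by $F_0$, and $\E|w_n|_q^2<\delta^3$. Thus
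$|w_n|_q\le\delta$ outside an event of probability less than $\delta$. When
$|w_n|_q\le\delta$, the minimizer $w'$ for $w_n$ satisfies
$\|w'-x\|\le1/k$ and $q(w')\le\delta$, by (\ref{eq:Rn}). Let $q_\sigma$ be
equal to $q$ outside the exceptional event, and to $0$ on it. Then $q_\sigma$
is $(1/k,\delta)$-small. Replacing $q$ by $q_\sigma$ changes each averaged
operator by at most $\delta$ in norm, so all the required approximations
hold within $2\delta$.
\end{proof}

\section{Closed Ideals and Their Consequences\label{sec:ideals}}

Fix the family given by Proposition \ref{pro:system}. For $a\in A$,
$\Lambda>0$, and a finite (possibly random) set $F$, define
\[
s_F(a,\Lambda)=|x|_F^2-\Lambda|a|_F^2.
\]
This is a weakly continuous linear function of $Q_F$. For
$1\le\beta<\omega_1$ put
\[
V_\beta(a,\Lambda)=\sup\{s_F(a,\Lambda):F\subset\Sigma_\beta\text{ finite}\},
\qquad V(a,\Lambda)=\inf_\beta V_\beta(a,\Lambda).
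\]
When $\Lambda$ is large, the inequality $V(a,\Lambda)>\eta>0$ says that, at
every level, some approximate ideal is close to $a$ and far from $x$.

\begin{lem}\label{lem:monotone}
The quantity $V_\beta(a,\Lambda)$ is nonincreasing in $\beta$.
\end{lem}

\begin{proof}
We show that $s_F\le V_\beta$ whenever all symbols of $F$ have level at least
$\beta$, by induction on the last symbol $\sigma$ of $F$. This is clear if
$\sigma$ has level $\beta$. Otherwise Proposition \ref{pro:system}(2) shows
that $s_F$ is a limit of averages of numbers $s_{F'}$, where
$F'=(F\setminus\{\sigma\})\cup G$ and $G\subset J_n$. For large $n$, all symbols
of $F'$ have level at least $\beta$ and precede $\sigma$.
\end{proof}

\begin{lem}\label{lem:condense}
Suppose that $V_\beta(xh_\beta,\Lambda)\ge\eta$ for $1\le\beta<\omega_1$. Then
$V(xh,\Lambda)\ge\eta$ for one of the vectors $h=h_\beta$.
\end{lem}

\begin{proof}
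Since $A$ is separable, one of these vectors, say $h$, has the property that
each of its neighborhoods contains $h_\beta$ for uncountably many $\beta$. Fix
$\alpha\geq1$. By Lemma \ref{lem:monotone}, $h$ is a limit of vectors $h_\beta$
with $V_\alpha(xh_\beta,\Lambda)\ge\eta$. The function $V_\alpha(\cdot,\Lambda)$
is Lipschitz on bounded sets, so $V_\alpha(xh,\Lambda)\ge\eta$.
\end{proof}

The next result improves $\Lambda$ by an arbitrary amount. The distance by
which $a$ must be moved depends only on the old value of $\Lambda$.

\begin{prop}\label{pro:descent}
Assume that $V(a,\Lambda)>\eta>0$, and let $\Lambda'>0$. There exists $h\in A$
such that
\[
\|h\|\le\|a\|,\qquad\|h-a\|\le\Lambda^{-1/2},\qquad V(xh,\Lambda')>\eta.
\]
\end{prop}

\begin{proof}
Fix $\gamma>0$ with $V(a,\Lambda)>\eta+3\gamma$. By Lemma \ref{lem:condense},
it suffices to find, for each $\beta\ge1$, a vector $h$ which satisfies the
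first two inequalities and $V_\beta(xh,\Lambda')\ge\eta+\gamma$.

Choose $F=\{\sigma_1<\dots<\sigma_r\}\subset\Sigma_{\beta+1}$ with
$s_F(a,\Lambda)>\eta+3\gamma$, and $\rho\in(0,1)$ with $1-\rho^r<\gamma$. By
Lemma \ref{lem:inherit} there exists $\ve>0$ such that
\begin{equation}\label{eq:useflat}
\Lambda'|xP_Ha|_{H[\rho]}^2\le\gamma
\end{equation}
for every finite set $H$ of symbols of size at most $\ve$.

Apply Proposition \ref{pro:system}(2) successively to
$\sigma_r,\sigma_{r-1},\dots,\sigma_1$. This is legitimate because each symbol
is replaced by symbols of level $\beta$, and these precede all the
$\sigma_i$. We obtain pairwise disjoint finite sets
$J^1,\dots,J^r\subset\Sigma_\beta$ of symbols of size at most $\ve$, such that
the union $R$ of the independent random sets $J^1[*],\dots,J^r[*]$ satisfies
\[
|x|_R^2-\Lambda|a|_R^2>\eta+3\gamma.
\]
Let $R[\rho]$ be obtained by retaining each element of $R$ independently
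with probability $\rho$. The set $R$ is defined using $r$ densities chosen
uniformly in $[0,1]$. The distribution of $R[\rho]$ is that of $R$,
conditioned on the event that all of these densities are at most $\rho$.
This event has probability $\rho^r$, and $|x|_G\le1$ for every $G$. Hence
$|x|_{R[\rho]}^2\ge|x|_R^2-\gamma$. Consequently, some value $H$ of $R$
satisfies
\[
|x|_{H[\rho]}^2-\Lambda|a|_H^2>\eta+2\gamma.
\]
In particular $\Lambda|a|_H^2\le1$. The vector $h=P_Ha$ therefore satisfies
$\|h\|\le\|a\|$ and $\|h-a\|\le\Lambda^{-1/2}$. By (\ref{eq:useflat}),
$s_{H[\rho]}(xh,\Lambda')>\eta+\gamma$. The same inequality then holds for
some value of $H[\rho]$, and this value is a subset of $\Sigma_\beta$.
\end{proof}

\begin{thm}\label{thm:main}
Every commutative Hilbertian algebra of dimension greater than one has a
nontrivial closed ideal.
\end{thm}

\begin{proof}
Otherwise Lemma \ref{lem:reduction} provides an algebra $A$ to which the
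preceding results apply. Let $c,K$ be given by Lemma \ref{lem:threshold} for
$\ve=1/2$, and put $\eta=c^2/2$ and $K_1=K$. Choose successively $b_n\ne0$,
$\Lambda_n\ge n$, and $K_{n+1}$ so that
\[
\|x^3b_n-x\|\le\frac{2^{-n-2}}{K_n},\qquad
\|b_n\|\Lambda_n^{-1/2}\le2^{-n-2},\qquad K_{n+1}=2\|b_n\|.
\]
We construct vectors $a_n=xg_n$ such that
\begin{equation}\label{eq:an}
\|g_n\|\le K_n,\qquad\|a_n-x\|\le\tfrac34-2^{-n},\qquad
V(a_n,\Lambda_n)>\eta.
\end{equation}

To begin, apply Lemma \ref{lem:threshold} at each level $\beta\ge1$, with
$\Lambda_1\gamma^2\le c^2/4$. It gives a vector $g$ with $\|g\|\le K$,
$\|xg-x\|\le1/4$, and $V_\beta(xg,\Lambda_1)\ge3c^2/4$. Lemma
\ref{lem:condense} now provides $g_1$.

Given $a_n$, apply Proposition \ref{pro:descent} with $a=a_n$,
$\Lambda=\Lambda_n$, and $\Lambda'=\Lambda_{n+1}\|b_n\|^2$. With the resulting
vector $h$, set $g_{n+1}=xb_nh$. Then $\|g_{n+1}\|\le K_{n+1}$, since
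$\|h\|\le\|a_n\|\le2$. The inequality $|a_{n+1}|_F\le\|b_n\|\,|xh|_F$ shows that
$V(a_{n+1},\Lambda_{n+1})\ge V(xh,\Lambda')>\eta$. Moreover,
\[
\|a_{n+1}-a_n\|\le\|x^2b_n(h-a_n)\|+\|(x^3b_n-x)g_n\|\le2^{-n-1}.
\]
Thus (\ref{eq:an}) holds for $n+1$.

The sequence $a_n$ converges to a vector $a$ with $\|a-x\|\le3/4$, so $a\ne0$.
Choose finite sets $F_n$ such that $s_{F_n}(a_n,\Lambda_n)>\eta$. Then
$|x|_{F_n}^2>\eta$ for every $n$, while
\[
|a|_{F_n}\le\|a-a_n\|+\Lambda_n^{-1/2}\to0.
\]
This contradicts Lemma \ref{lem:null}.
\end{proof}

We now drop the standing assumption on $A$, and turn to algebras of
operators.

\begin{thm}\label{thm:denom}
Let $\mathcal A\subset\mathcal L(\mathcal H)$ be a commutative algebra, where
$\dim\mathcal H>1$. Assume that there are a vector $h_0$ and a countable set
$\mathcal D\subset\mathcal A\setminus\{0\}$ such that each $h\in\mathcal H$
satisfies $Bh\in\mathcal Ah_0$ for some $B\in\mathcal D$. Then $\mathcal A'$,
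and hence $\mathcal A$, has a nontrivial closed invariant subspace.
\end{thm}

\begin{proof}
We may replace $\mathcal A$ by its weak closure. For $B\in\mathcal D$ and
$n\ge1$, the set of vectors $h$ such that $Bh=Xh_0$ for some $X\in\mathcal A$
with $\|X\|\le n$ is closed. One of these sets has an interior point, by the
Baire category theorem. Thus $B\mathcal H\subset\mathcal Ah_0$ for a single
$B\in\mathcal D$.

Suppose that $\mathcal A'$ is transitive. Then $B$ is injective and has dense
range. Hence $\mathcal Ah_0$ is dense, and no nonzero operator in
$\mathcal A'$ annihilates $h_0$. For $h\in\mathcal H$, let $X_h$ be the unique
operator in $\mathcal A$ with $X_hh_0=Bh$. The map $h\mapsto X_h$ is linear
and has closed graph, so it is bounded. Define $h\cdot k=X_hk$. The identity
$B(h\cdot k)=X_hX_kh_0$ shows that this product is commutative and that
$X_{h\cdot k}=X_hX_k$, so it is also associative. Thus $\mathcal H$ is a
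commutative Hilbertian algebra, and it has a nontrivial closed ideal
$\mathcal M$ by Theorem \ref{thm:main}.

Let $\mathcal N\subset\mathcal M$ be the closed span of the products
$m\cdot k$ with $m\in\mathcal M$ and $k\in\mathcal H$. This space is not zero,
because $m\cdot h_0=Bm$. It is invariant for $\mathcal A'$, because
$Y(m\cdot k)=m\cdot Yk$ for $Y\in\mathcal A'$. This is a contradiction.
\end{proof}

Our second application follows the reduction of Cusack \cite{Cusack}. The
separating space $\mathfrak S$ of a linear map $S:E\to F$ between Banach spaces
consists of the limits of sequences $Se_n$ with $e_n\to0$. We use the
following stability lemma \cite{JS}. If $T_n$ and $R_n$ are bounded operators
on $E$ and $F$, respectively, and each $ST_n-R_nS$ is continuous, then the
sequence $\overline{R_1\cdots R_n\mathfrak S}$ is eventually constant.

\begin{cor}
Let $A$ be a commutative Hilbertian algebra without nonzero nilpotent
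elements. Every derivation $A\to A$ is continuous, and so is every
homomorphism from a Banach algebra onto $A$.
\end{cor}

\begin{proof}
Let $S$ be such a map, and suppose that its separating space $\mathfrak S$ is
not zero. This space is a closed ideal, and the stability lemma applies when
the $R_n$ are multiplications by elements of $A$. Hence there is a nonzero
closed ideal $\mathcal I\subset\mathfrak S$ such that
$\overline{b\mathcal I}$ is either $0$ or $\mathcal I$ for every $b\in A$. For
$b\in\mathcal I\setminus\{0\}$ the second alternative holds, since $b^2\ne0$.
Thus the algebra $\mathcal I$ has no nontrivial closed ideals, and Theorem
\ref{thm:main} shows that it is spanned by an idempotent $e$.

Define a character $\chi$ of $A$ by $ae=\chi(a)e$. If $S$ is a homomorphism,
then $\chi\circ S$ is a character, so it is continuous. If $S$ is a derivation,
then $Se=0$ and $eSa=S(ea)=0$, so $\chi\circ S=0$. In both cases $\chi$ vanishes
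on $\mathfrak S$, contrary to $\chi(e)=1$. The closed graph theorem completes
the proof.
\end{proof}

\section{A Transitive Confluent Algebra\label{sec:example}}

We show that countability cannot be omitted from Theorem \ref{thm:denom}.
Put $d_1=2$ and $d_{k+1}=d_k^2$. Let $\mathcal E_k$ be the span of the monomials
$z,z^2,\dots,z^{d_k-1}$, with the product $\circ_k$ given by multiplication
modulo $z^{d_k}$. Note that $\circ_1=0$. The truncation
$\kappa_k:\mathcal E_{k+1}\to\mathcal E_k$ is a homomorphism.

\begin{lem}\label{lem:step}
Given a Hilbert space norm on $\mathcal E_k$ and $\ve>0$, the norm extends to a
Hilbert space norm on $\mathcal E_{k+1}$ with the following properties, where
$\pi_k$ is the orthogonal projection onto $\mathcal E_k$.
\begin{enumerate}
\item $\|a\circ_{k+1}b-\pi_ka\circ_k\pi_kb\|\le\ve\|a\|\|b\|$ for
$a,b\in\mathcal E_{k+1}$.
\item There is a linear map $\iota_k:\mathcal E_k\to\mathcal E_{k+1}$ with
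$\pi_k\iota_k=0$, $\kappa_k\iota_k=I$, and $\|\iota_k\|\le\ve$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $d=d_k$, and let $\mathcal M$ be the maximal ideal of
$\mathbb C[z,t]/(z^d,t^d)$. The substitution $t\mapsto z$ is a homomorphism
$\pi$ of $\mathcal M$ onto its subalgebra $\mathcal E_k$. Its kernel is the
direct sum of its homogeneous parts $\mathcal J_n$, $n\ge1$. Fix Hilbert space
norms on these parts. For $0<s<1$, multiply the norm of $\mathcal J_n$ by
$s^{2n-1}$, and declare $\mathcal E_k,\mathcal J_1,\mathcal J_2,\dots$ to be
mutually orthogonal. Since
$\mathcal E_k\mathcal J_n\subset\bigoplus_{m>n}\mathcal J_m$ and
$\mathcal J_n\mathcal J_m\subset\mathcal J_{n+m}$, the bilinear map
$(a,b)\mapsto ab-\pi(a)\pi(b)$ has norm $O(s)$. So does the linear map
$\iota_k:a(z)\mapsto a(z)-a(t)$. Fix $s$ so that both norms are less than
$\ve$.

For $\tau>0$, identify $\mathcal M$ with $\mathcal E_{k+1}$ by the linear map
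$z^jt^i\mapsto\tau^{-i}z^{j+di}$. This map fixes $\mathcal E_k$, and it turns
$\kappa_k$ into the substitution $t\mapsto0$, so (2) holds. It turns
$\circ_{k+1}$ into the product determined by the relations $z^d=\tau t$ and
$t^d=0$. This product tends to that of $\mathcal M$ as $\tau\to0$, so (1) holds
for small $\tau$.
\end{proof}

Start with $\|z\|=1$ and $K_0=1$. Given the norm on $\mathcal E_k$, put
$C_k=\prod_{i<k}\|\kappa_i\|\ge1$, and apply the lemma with
\[
\ve_k=8^{-k}C_k^{-2}K_{k-1}^{-1}.
\]
The vector $\theta_k=z-\iota_kz$ satisfies $\pi_k\theta_k=z$,
$\kappa_k\theta_k=0$, and $\|\theta_k\|\le2$. Consider the compact set
\[
\mathcal U_k=\{u\in\mathcal E_{k+1}:\|u\|\le2^k,\ \|\kappa_ku\|\ge1/(kC_k)\}.
\]
Each $u\in\mathcal U_k$ vanishes at the origin to order less than $d_k$, while
$\theta_k$ is divisible by $z^{d_k}$. Hence
$\theta_k\in u\circ_{k+1}\mathcal E_{k+1}$. By compactness, there is a finite
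set $\mathcal Y_k\subset\mathcal E_{k+1}$ such that each $u\in\mathcal U_k$
satisfies
\begin{equation}\label{eq:cure}
\|y\circ_{k+1}u-\theta_k\|<1/(kC_{k+1})
\end{equation}
for some $y\in\mathcal Y_k$. Choose a bound $K_k\ge K_{k-1}$ for the norms of
these vectors $y$. This completes the inductive choice of the norms.

Give $\Omega=\{0,1\}^{\mathbb N}$ the uniform product measure. Changing
finitely many coordinates preserves null sets, so we will omit the words
`almost everywhere'. Let $\varphi_k=\pi_k$ if $\omega_k=0$, and
$\varphi_k=\kappa_k$ if $\omega_k=1$. A \emph{section} is a sequence $f=(f_k)$
of measurable functions $f_k:\Omega\to\mathcal E_k$ such that $f_k$ depends
only on $\omega_k,\omega_{k+1},\dots$, and $f_k=\varphi_kf_{k+1}$. Set
\[
\|f\|^2=\sum_k2^{-k}\E\|f_k\|^2,\qquad
\|f\|_\infty=\sup_k\operatorname{ess\,sup}\|f_k\|.
\]
The sections with $\|f\|<\infty$ form a separable Hilbert space $\mathcal H$. We
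call $f$ bounded if $\|f\|_\infty<\infty$.

A polynomial $p\in\mathcal E_n$ is identified with the bounded section for
which $p_k=p$ when $k\ge n$. In particular, $\mathcal H$ is infinite
dimensional. For $f\in\mathcal H$, consider the polynomial $p^{(n)}=\E f_n$.
For $k\le n$, its $k$th component is the conditional expectation of $f_k$
given $\omega_1,\dots,\omega_{n-1}$. Its remaining components contribute at
most $2^{-n}\E\|f_n\|^2$ to the square of the norm. Hence
\begin{equation}\label{eq:approx}
\|p^{(n)}-f\|\to0,\qquad\|p^{(n)}\|_\infty\le\|f\|_\infty.
\end{equation}

For a bounded section $f$ and $g\in\mathcal H$, define
\[
(fg)_k=\lim_{n\to\infty}\varphi_k\cdots\varphi_{n-1}(f_n\circ_ng_n).
\]
By Lemma \ref{lem:step}(1) and the multiplicativity of $\kappa_j$, the vector
$\varphi_j(f_{j+1}\circ_{j+1}g_{j+1})$ is within
$\ve_j\|f_{j+1}\|\|g_{j+1}\|$ of $f_j\circ_jg_j$. Thus the limit exists, and
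pointwise we have
\begin{equation}\label{eq:up}
\|(fg)_k-f_k\circ_kg_k\|\le\sum_{j\ge k}C_j\ve_j\|f_{j+1}\|\|g_{j+1}\|.
\end{equation}
Let $m\le k$, and let $\omega'$ be obtained from $\omega$ by setting its first
$k-1$ coordinates equal to zero. Iterating Lemma \ref{lem:step}(1), we obtain
\begin{equation}\label{eq:down}
\|(f_k\circ_kg_k)(\omega)-(f_m\circ_mg_m)(\omega')\|
\le\sum_{j=m}^{k-1}\ve_j\|f_{j+1}(\omega')\|\|g_{j+1}(\omega')\|.
\end{equation}
Here $f_{j+1}(\omega')$ and $g_{j+1}(\omega')$ are orthogonal projections of
$f_k(\omega)$ and $g_k(\omega)$. These estimates, with $m=1$, give
$\|fg\|\le\|f\|_\infty\|g\|$.

Write $M_fg=fg$ and $T=M_z$. The product of sections is commutative when both
factors are bounded, and it agrees with the usual product on polynomials.
Hence $M_p=p(T)$ for polynomials $p$ without constant term, and $z$ is cyclic
for $T$. If $f$ is bounded, then (\ref{eq:approx}) shows that the operators
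$M_{p^{(n)}}$ are uniformly bounded and converge to $M_f$ on polynomials.
Therefore $M_f\in\mathcal W_T$.

\begin{lem}\label{lem:interp}
Let $y:\Omega\to\mathcal E_m$ be a measurable function of
$\omega_m,\omega_{m+1},\dots$, with $\|y\|\le K$ everywhere. There is a bounded
section $Y$ such that $Y_m=y$ and $\|Y_k\|\le2K$ for $k\ge m$. For $k\ge m$,
$Y_k(\omega)=0$ unless $y$ is nonzero at some point which agrees with $\omega$
from the $k$th coordinate on.
\end{lem}

\begin{proof}
Set $Y_m=y$, and $Y_k=\varphi_kY_{k+1}$ for $k<m$. For $k\ge m$, let $Y_k^i$ be
obtained from $Y_k$ by setting $\omega_k=i$, and define
$Y_{k+1}=Y_k^0+\iota_k(Y_k^1-Y_k^0)$. Then $\pi_kY_{k+1}=Y_k^0$ and
$\kappa_kY_{k+1}=Y_k^1$. The bound follows from $\prod_k(1+2\ve_k)<2$, and the
last assertion follows by induction.
\end{proof}

\begin{thm}\label{thm:example}
The algebra $\mathcal W_T$ is transitive and confluent, and it has the
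closability property.
\end{thm}

\begin{proof}
Let $u\in\mathcal H\setminus\{0\}$, and let $G_n$ be the event that
$u_{n+1}\in\mathcal U_n$. We claim that $\Prob(G_n)\to1$. The inequality
$\|u_{n+1}\|\le2^n$ fails with probability at most $2^{1-n}\|u\|^2$. Let $N_n$ be
the event that $\|\kappa_nu_{n+1}\|<1/(nC_n)$, and fix $l$ with $u_l\ne0$. For
$n\ge l$ we have $\|u_l\|<1/n$ on $N_n\cap\{\omega_n=1\}$. On the other hand,
$N_n$ depends only on the coordinates after the $n$th. Approximating
$\|u_l\|^2$ in $L^1$ by functions of finitely many coordinates, we obtain
\[
\int_{N_n\cap\{\omega_n=1\}}\|u_l\|^2\,d\Prob
=\tfrac12\Prob(N_n)\,\E\|u_l\|^2+o(1).
\]
Hence $\Prob(N_n)\to0$, and the claim follows.

On $G_n$, let $y$ be the first element of $\mathcal Y_n$ which satisfies
(\ref{eq:cure}) for $u_{n+1}$, and put $y=0$ elsewhere. Let $Y$ be given by
Lemma \ref{lem:interp} with $m=n+1$. We show that $\|Yu-\theta_n\|\to0$ as
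$n\to\infty$. Write $\|\cdot\|_2$ for the norm in $L^2(\Omega)$. By
(\ref{eq:cure}) and (\ref{eq:up}), $(Yu)_{n+1}=1_{G_n}\theta_n+r$, where
\[
C_{n+1}\|r\|_2\le\frac1n+2K_n\sum_{j>n}C_j^2\ve_j2^{(j+1)/2}\|u\|\to0.
\]
The components of $\theta_n$ have norm at most $2$. It follows that
\[
\|(Yu-\theta_n)_k\|_2\le C_{n+1}\|r\|_2+2(1-\Prob(G_n))^{1/2},\qquad k\le n+1,
\]
and this tends to zero. For $k>n+1$, we use (\ref{eq:up}), (\ref{eq:down}) with
$m=n+1$, and the bound $\|y\circ_{n+1}u_{n+1}\|\le3$. These give
$\|(Yu)_k\|_2\le3+\|u_k\|_2+\|u\|$. Because of the weights $2^{-k}$, the
contribution of these components to $\|Yu-\theta_n\|$ tends to zero as well.

We have $(\theta_n)_k=(1-\omega_n)z$ for $k\le n$, so $\theta_n\to z/2$ weakly in
$\mathcal H$. Thus $z\in\overline{\mathcal W_Tu}$, and $u$ is cyclic. This proves
transitivity. Since $\mathcal W_T$ is commutative, all of its nonzero elements
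are injective. In particular, $T$ is injective.

Now let $h\in\mathcal H$. The set
\[
F=\{\omega:\|h_j(\omega)\|\le2^jR\text{ for all }j\}
\]
has measure at least $1-\|h\|^2/R^2$, which is positive for large $R$. Apply
Lemma \ref{lem:interp} with $m=1$ and $y=1_Fz$, and call the resulting nonzero
bounded section $v$. If $v_j(\omega)\ne0$, then some point of $F$ agrees with
$\omega$ from the $j$th coordinate on, and hence $\|h_j(\omega)\|\le2^jR$.
Therefore $\|v_j\|\|h_j\|\le2^{j+1}R$ for all $j$. By (\ref{eq:up}), and
(\ref{eq:down}) with $m=1$, the section $vh$ is bounded. We conclude that
\[
TM_vh=M_{vh}z,\qquad TM_v,\,M_{vh}\in\mathcal W_T.
\]
The operator $M_v$ is not zero because $M_vz=Tv\ne0$, so $TM_v$ is injective.
Thus $z$ is rationally strictly cyclic for $\mathcal W_T$. The remaining
assertions follow from the results of \cite{BDFP} recalled in Section
\ref{sec:prelim}.
\end{proof}

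The algebra $\mathcal W_T$ is commutative, and therefore proper. Thus, in the
density theorem for algebras with the closability property, $2$-transitivity
cannot be weakened to transitivity, even for confluent algebras with a single
generator. By Theorem \ref{thm:denom}, no countable set of denominators
suffices for this example.

The proof of Proposition \ref{pro:flat} relies on the orthogonality of the
projections $D_S$. We do not know whether Theorem \ref{thm:main} holds for all
commutative Banach algebras which are reflexive as Banach spaces.

\end{document}
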